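\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\thf}{\tfrac12}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\leg}[1]{\left(\frac{#1}{p}\right)}

\begin{document}

\title[The exponent $11/32$ for twists of composite conductor]{Shifted convolutions and the exponent $11/32$ for twists of composite conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate shifted convolutions which are weighted by a complete character sum, and in which the shift is a product of two variables. As an application, let $f$ be a primitive holomorphic cusp form and $\chi$ a primitive character of odd conductor $Q$, prime to the level. We show that $L(\frac12,f,\chi)\ll Q^{11/32+\epsilon}$ whenever no prime factor of $Q$ exceeds $Q^{3/4}$. This improves the Burgess exponent $3/8$, and it applies to squares of primes and to products of two primes of similar size.
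\end{abstract}

\maketitle

\section{Introduction}

In 1963, in \cite{Bu}, Burgess proved that a primitive Dirichlet character $\chi$ of conductor $Q$ satisfies
$$
L(\thf,\chi)\ll Q^{3/16+\epsilon}.
$$
Fifteen years later Heath-Brown, in \cite{HB}, showed that a factorization of the conductor can be used to do better. If $D$ divides $Q$, his analog of van der Corput's method gives
\begin{equation}\label{HB}
L(\thf,\chi)\ll Q^\epsilon\left(D^{1/2}+(Q/D)^{1/4}\right).
\end{equation}
When $D$ is close to $Q^{1/3}$ this is the Weyl bound $Q^{1/6+\epsilon}$. When $Q$ is the square of a prime, or a product of two primes of the same size, \eqref{HB} says no more than convexity. The Weyl bound for all conductors was eventually obtained by a different route, by Conrey and Iwaniec \cite{CI} for real characters and by Petrow and Young \cite{PY1,PY2} in general. Their proofs depend on the non-negativity of certain central values.

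The central values of twists of a cusp form by complex characters have no such sign, and so for them the factorization of $Q$ remains important. In this paper we show that a divisor near $Q^{1/2}$, which is of no use in \eqref{HB}, leads to a substantial saving once the amplifier is factored as well.

\subsection{A bound below the Burgess exponent}
Let $f$ be a primitive holomorphic cusp form of weight $k$, level $N_0$ and character $\chi_1$, and write
$$
f(z)=\sum_{m\ge1}A(m)m^{(k-1)/2}e^{2\pi imz},\qquad L(s,f,\chi)=\sum_{m\ge1}\frac{A(m)\chi(m)}{m^s}.
$$
For $L(\thf,f,\chi)$ the convexity, Burgess and Weyl exponents of $Q$ are $1/2$, $3/8$ and $1/3$.

Duke, Friedlander and Iwaniec \cite{DFI} were the first to go below $1/2$. The exponent $3/8$ is due to Bykovskii \cite{By} and to Blomer and Harcos \cite{BH}. In \cite{HH}, Hoffstein and Hulse continued a shifted double Dirichlet series and deduced, for $k$ even and $N_0$ square free, that
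$$
L(\thf,f,\chi)\ll_{f,\epsilon}Q^{3/8+\theta/4+\epsilon},
$$
where $\theta$ is an exponent toward the Ramanujan conjecture.

Smaller exponents are known in special situations. Real characters are treated in \cite{CI,PY1}. For $f$ of level one and $Q=p^r$, Blomer and Mili\'cevi\'c \cite{BM1} proved the bound $p^{7/6}Q^{1/3+\epsilon}$ for odd $p$, and Munshi and Singh \cite{MS} proved the bound $Q^{1/3+\epsilon}$ when $3\mid r$. Neither of these improves on $3/8$ when $Q=p^2$. Our main result, proved in Section~\ref{sect:sub}, is the following.

\begin{theorem}\label{thm:sub}
Let $f$ be a primitive holomorphic cusp form of any weight, level $N_0$ and character. Let $\chi$ be a primitive character modulo $Q$, with $(Q,2N_0)=1$. Then for every divisor $D$ of $Q$,
\begin{equation}\label{main}
L(\thf,f,\chi)\ll_{f,\epsilon}Q^\epsilon\left(Q^{3/8}D^{-1/8}+Q^{5/16}D^{1/16}\right).
\end{equation}
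In particular, if $P$ is the largest prime factor of $Q$, then
\begin{equation}\label{main2}
L(\thf,f,\chi)\ll_{f,\epsilon}Q^\epsilon\left(Q^{11/32}+Q^{1/4}P^{1/8}\right).
\end{equation}
\end{theorem}

The factors $D$ and $Q/D$ need not be coprime. By \eqref{main2}, the exponent $11/32=3/8-1/32$ holds whenever $P\le Q^{3/4}$. This exponent lies three quarters of the way from the Burgess exponent to the Weyl exponent. The condition on $P$ is met by every $p^r$ with $r\ge2$, and by a set of integers of density $1-\log\frac43=0.712\ldots$.

\begin{remark}
One would like to have the Weyl bound for every $Q$, and we fall short of this. The estimate \eqref{main} gives it when $Q$ has a divisor of size $Q^{1/3+o(1)}$. For prime $Q$ it gives only the Burgess exponent.
\end{remark}

\subsection{The shifted convolutions involved}
For an integer matrix $\gamma=\mat abcd$ put
\begin{equation}\label{Kdef}
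K_\chi(\gamma)=\sum_{z\bmod Q}\chi(az+b)\bar\chi(cz+d)\bar\chi(z).
\end{equation}
Following Bykovskii \cite{By}, we regard $f$ as a form of level $N_0Q$ and amplify it by Hecke operators. As in the work of Fouvry, Kowalski and Michel \cite{FKM}, this produces a sum of $K_\chi(\gamma)$ over matrices with $ad$, $bc$ and $ad-bc$ all of size at most $M$, where $M^{1/2}$ is the length of the amplifier. If that sum is $O(Q^{1+\epsilon}M)$, then $L(\thf,f,\chi)\ll Q^{1/2+\epsilon}M^{-1/4}$. Square root cancellation in each term allows $M=Q^{1/2}$, and gives the exponent $3/8$.

We view the sum instead as a convolution in the variables $ad$ and $bc$, with the determinant as the shift. The next theorem, proved in Section~\ref{sect:sums}, finds cancellation between its terms.

\begin{theorem}\label{thm:sum}
Let $\chi$ be primitive modulo an odd number $Q$, let $D\mid Q$, and let $U,V\ge1$ with $UV\le Q$. Let $\xi_\ell$ and $\eta_v$ be bounded sequences supported on integers prime to $Q$ in $[U,4U]$ and $[V,4V]$ respectively. Let $\alpha(a,d)$ and $\beta(b,c)$ be bounded, and supported where $0<|ad|\ll UV$ and $0<|bc|\ll UV$. Then
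$$
\sum_{\ell,v}\xi_\ell\eta_v\sum_{ad-bc=\ell v}\alpha(a,d)\beta(b,c)K_\chi\mat abcd\ll Q^{1+\epsilon}\,UV\,\Delta(U,V),
$$
where
$$
\Delta(U,V)=\left(1+\frac{VD}{Q}\right)^{1/2}\left(1+\frac{U^2V}{(QD)^{1/2}}\right)^{1/2}.
$$
\end{theorem}

For $D=Q^{1/2}$ one may take $U=Q^{1/8}$ and $V=Q^{1/2}$, so that $M=UV=Q^{5/8}$. With $U=1$ one could not go past $M=Q^{1/2}$, so it is essential that the shift factors.

The proof applies the Cauchy--Schwarz inequality with $v$ and a residue class modulo $D$ outside the square, and with $\ell$ inside. Giving up a part of the modulus in this way goes back to \cite{HB}, and was used for bilinear forms in \cite{BM2}. What remains is a matrix to the modulus $Q/D$, and we need a sharp bound for its operator norm. For a prime modulus we get this from the symmetry of an invariant trilinear form, in the spirit of Bernstein and Reznikov \cite{BR}, together with Deligne's theorem. For a prime power we use a $p$-adic version of an argument of H\"ormander \cite{Ho}.

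\subsection{An outline of the argument}
In Section~\ref{sect:period} the central value is bounded by a period, and the Hecke translates of that period are expressed in terms of $K_\chi$. In Section~\ref{sect:K} the sums $K_\chi$ are evaluated. The operator norms are estimated in Section~\ref{sect:prime} for primes and in Section~\ref{sect:power} for higher prime powers. Section~\ref{sect:sums} contains the proof of Theorem~\ref{thm:sum}, and Section~\ref{sect:sub} that of Theorem~\ref{thm:sub}.

\begin{remark}
Implied constants may depend on $f$ and $\epsilon$, and the value of $\epsilon$ may change from line to line. In statements about a single prime power the implied constants are absolute. We write $e_q(x)=e^{2\pi ix/q}$, and $\ord$ for the valuation on $\Z_p$. For a function on a finite set $\|\cdot\|$ is the $\ell^2$ norm with respect to counting measure, and for a matrix it is the corresponding operator norm.
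\end{remark}

\section{A period and its Hecke translates}\label{sect:period}

For $g=\mat abcd\in GL_2^+(\R)$ set
$$
F(g)=(\det g)^{k/2}(ci+d)^{-k}f(g\cdot i),\qquad F_Q(g)=F\left(\mat100Q g\right).
$$
These functions are bounded. For $y>0$ put $g_z=y^{-1/2}\mat yz01$ and
\begin{equation}\label{Idef}
I(y)=\sum_{z\bmod Q}\bar\chi(z)F_Q(g_z)=\tau(\bar\chi)\sum_{m\ge1}\frac{A(m)\chi(m)}{m^{1/2}}\left(\frac{my}Q\right)^{k/2}e^{-2\pi my/Q},
\end{equation}
where $\tau(\bar\chi)$ is the Gauss sum.

\begin{proposition}\label{prop:LtoI}
We have
$$
L(\thf,f,\chi)\ll Q^{1/4+\epsilon}+Q^{-1/2+\epsilon}\max_{N_0^{-1/2}\le y\le Q^{1/2}}|I(y)|.
$$
\end{proposition}

\begin{proof}
Hecke's integral gives $\int_0^\infty I(y)\,dy/y=\tau(\bar\chi)(2\pi)^{-k/2}\Gamma(k/2)L(\thf,f,\chi)$. Since $(Q,N_0)=1$, the twist of $f$ by $\chi$ is primitive of level $N_0Q^2$, and the Fricke involution shows that $|I(y)|=|I(1/(N_0y))|$. By \eqref{Idef} and Deligne's bound for $A(m)$ we have $I(y)\ll Q^{1/2}(Q/y)^{1/2+\epsilon}$, and we use this for $y>Q^{1/2}$.
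\end{proof}

For $t\ge1$ prime to $N_0Q$, let $\mathcal M_t$ be the set of integer matrices $\mat abcd$ of determinant $t$ with $N_0\mid c$ and $Q\mid b$. The group $\Gamma=\mathcal M_1$ is conjugate to $\Gamma_0(N_0Q)$. Let $\mathcal L$ be the space of functions on $SL_2(\R)$ which satisfy $\varphi(\gamma g)=\bar\chi_1(a_\gamma)\varphi(g)$ for $\gamma\in\Gamma$ and are square integrable modulo $\Gamma$. Here $a_\gamma$ is the upper left entry, and the Haar measure is fixed independently of $Q$. Then $F_Q\in\mathcal L$, and
\begin{equation}\label{Fnorm}
\langle F_Q,F_Q\rangle\ll[SL_2(\Z):\Gamma]\ll Q^{1+\epsilon}.
\end{equation}
The Hecke operators on $\mathcal L$ are
$$
T_t\varphi(g)=t^{-1/2}\sum_{\gamma\in\Gamma\backslash\mathcal M_t}\chi_1(a_\gamma)\varphi(t^{-1/2}\gamma g).
$$
They are multiplicative in $t$, and satisfy the usual relations
\begin{equation}\label{hecke}
T_tF_Q=A(t)F_Q,\qquad T_t^*=\bar\chi_1(t)T_t,\qquad T_\ell^2=T_{\ell^2}+\chi_1(\ell)\quad(\ell\text{ prime}).
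\end{equation}
We work with a compactly supported kernel, as in \cite{IS}.

\begin{proposition}\label{prop:kernel}
There is a function $W\in C_c^\infty(SL_2(\R))$, depending only on $f$, with the following property. For each $y>0$ there is $\Psi_y\in\mathcal L$ such that $I(y)=\langle F_Q,\Psi_y\rangle$ and, for $(t,N_0Q)=1$,
\begin{equation}\label{geom}
\langle T_t\Psi_y,\Psi_y\rangle=t^{-1/2}\sum_{\substack{ad-bc=t\\N_0\mid c}}\chi_1(a)\,W\left(t^{-1/2}\mat a{b/y}{cy}d\right)K_\chi\mat abcd.
\end{equation}
\end{proposition}

\begin{proof}
The function $F$ has a fixed weight and is an eigenfunction of the Casimir operator. By \cite[Theorem 1]{HC} there is therefore an $\omega\in C_c^\infty(SL_2(\R))$ with $\int\omega(g')F(gg')\,dg'=F(g)$. The same identity holds for the left translate $F_Q$. Put
$$
\Psi_y(g)=\sum_{0\le z<Q}\chi(z)\sum_{\gamma\in\Gamma}\chi_1(a_\gamma)\,\bar\omega(g_z^{-1}\gamma g).
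$$
Unfolding gives $\langle\varphi,\Psi_y\rangle=\sum_z\bar\chi(z)\int\omega(g')\varphi(g_zg')\,dg'$ for $\varphi\in\mathcal L$. Taking $\varphi=F_Q$ we obtain $I(y)$. Taking $\varphi=T_t\Psi_y$ we obtain
$$
t^{-1/2}\sum_{z,z'}\chi(z)\bar\chi(z')\sum_{\gamma\in\mathcal M_t}\chi_1(a_\gamma)W(t^{-1/2}g_z^{-1}\gamma g_{z'}),\qquad W(g)=\int\bar\omega(gg')\omega(g')\,dg'.
$$
Write $\gamma=\mat1z01\mat abcd\mat1{-z'}01$ and $x=-z'$. Then $\gamma\in\mathcal M_t$ exactly when $ad-bc=t$, $N_0\mid c$, and
$$
z(cx+d)\equiv-(ax+b)\pmod Q.
$$
In that case $a_\gamma\equiv a\pmod{N_0}$. Also $(cx+d,Q)=1$, because a common factor of $ax+b$ and $cx+d$ divides $t$. The sum of $\chi(z)\bar\chi(z')$ over the solutions of the congruence is thus \eqref{Kdef}.
\end{proof}

\section{The evaluation of $K_\chi$}\label{sect:K}

By the Chinese remainder theorem, $K_\chi$ is a product of similar sums to prime power moduli. In this section and the next two, $\chi$ is a primitive character modulo $q=p^r$, with $p$ odd. When $r=1$ we put
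\begin{equation}\label{Hdef}
H(m,n)=\sum_{z\bmod p}\chi(mz+n)\bar\chi(z(z+1)).
\end{equation}
Weil's bound gives $H(m,n)\ll p^{1/2}$. When $r\ge2$ there is a unit $\kappa$ such that $\chi(x)=e_q(\kappa\log x)$ for $x\equiv1\pmod p$, where $\log$ is the $p$-adic logarithm.

\begin{proposition}\label{prop:K}
Let $q\ne27$. There are bounded functions $g_0,\dots,g_r$ on $\Z_p$, with $g_j$ supported on $p^{2j}\Z_p$ and of period $p^{r+j}$, for which the following holds. Suppose that $p\nmid t=ad-bc$, and let $j=\min(\ord b,\ord c,r)$. If $p\nmid d$, then
\begin{equation}\label{Keval}
K_\chi\mat abcd=\chi(t)\bar\chi(d)^2\,(qp^j)^{1/2}\,g_j(bc/t).
\end{equation}
If $p$ divides both $a$ and $d$, then $K_\chi=0$, unless $q=p$ and $\chi$ is real, when $K_\chi=(p-1)\chi(bc)$.

For $r=1$ we have $g_0(u)=p^{-1/2}H(1+u,u)$. For $j\le r-2$ we have
\begin{equation}\label{gj}
g_j(u)=\varepsilon_j\sum_{\substack{w^2=-u\\ \ord w=j}}\leg{w/p^j}^{r-j}\chi(1-w)^2,
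\end{equation}
where $|\varepsilon_j|=1$ and the sum is over $w\in\Z_p$.
\end{proposition}

The remaining case, $p\mid d$ and $p\nmid a$, is reduced to \eqref{Keval} by the substitution $z\to\bar z$, which gives
\begin{equation}\label{flip}
K_\chi\mat abcd=K_{\bar\chi}\mat dcba.
\end{equation}

\begin{proof}
If $j=r$ then $K_\chi=(q-q/p)\chi(a)\bar\chi(d)$, and we take $g_r=1-1/p$ on $p^{2r}\Z_p$.

Let $r=1$ and $j=0$. If $p\nmid cd$, the substitution $z\to zd\bar c$ gives $K_\chi=\bar\chi(d)^2H(ad,bc)$. If $p\mid c$, both sides of this identity equal $-\chi(a)\bar\chi(d)$. If $p$ divides $a$ and $d$, then $K_\chi=\chi(b)\bar\chi(c)\sum_z\bar\chi(z)^2$.

Let $r\ge2$ and $j=r-1$. Expanding $\chi$ about $1$ gives
$$
K_\chi=\chi(a)\bar\chi(d)\,p^{r-1}S(1,-\kappa^2p^{-2j}bc\,\bar t;p),
$$
and \eqref{Keval} follows from Weil's bound for the Kloosterman sum.

Finally let $j\le r-2$. We are summing $\chi(R(z))$, with $R(z)=(az+b)/(z(cz+d))$, over those $z$ for which $z$, $az+b$ and $cz+d$ are units. Only such $z$ are considered below. We have
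$$
\frac{R'(z)}{R(z)}=-\frac{B(z)}{z(az+b)(cz+d)},\qquad B(z)=cz(az+b)+b(cz+d).
$$
The polynomial $p^{-j}B$ has no zero modulo $p$ unless $\ord b=\ord c=j$, and it has none if $p$ divides both $a$ and $d$. In the other cases $p^{-j}B'(z)=2p^{-j}c(az+b)$ is a unit, so the zeros lift uniquely to $\Z_p$. For $p\nmid d$ they are the points
$$
z=\frac{dw}{c(1-w)},\qquad w^2=-\frac{bc}t,\quad w\not\equiv1\pmod p.
$$
At such a point $az+b=tw/c$ and $cz+d=d/(1-w)$, and hence
$$
R(z)=\frac{t(1-w)^2}{d^2},\qquad \frac12\left(\frac{R'}R\right)'(z)=-\frac w{z^2}.
$$
The summand has period $p^{r-j}$. We apply stationary phase to that modulus, as in \cite[\S12.3]{IK}: replace $z$ by $z+p^{\lfloor(r-j)/2\rfloor}x$, expand $\log R$ in powers of $x$, and sum over $x$. The terms of degree three and higher vanish modulo $q$, since $q\ne27$. Only the zeros of $B$ contribute, and each gives
$$
p^j\cdot p^{(r-j)/2}\,\varepsilon_j\leg{w/p^j}^{r-j}\chi(R(z)),
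$$
where $\varepsilon_j$ depends only on $\kappa$ and $p^{r-j}$. This proves \eqref{Keval} with \eqref{gj}. The class of $u$ modulo $p^{r+j}$ determines $\pm w$ modulo $q$, which gives the period.
\end{proof}

\section{An operator norm modulo a prime}\label{sect:prime}

This section is devoted to the following estimate.

\begin{proposition}\label{prop:prime}
Let $\chi$ be a non-trivial character modulo $p$, and let $p\nmid h$. Then the $p\times p$ matrix
$$
M_h(m,n)=H(m,n)\overline{H(m+h,n+h)}
$$
satisfies $\|M_h\|\ll p^{3/2}$.
\end{proposition}

We may assume that $p$ is large.

\subsection{An equivariant operator}
Let $\PP=\F_p\cup\{\infty\}$ and $G=PGL_2(\F_p)$. Represent $x\in\F_p$ by the vector $(x,1)$ and $\infty$ by $(1,0)$, and let $[x,y]$ be the determinant of the two representatives. Put
$$
\Theta(x,y,z)=\chi([x,y])\,\bar\chi([x,z])\,\bar\chi([y,z]).
$$
This expression is homogeneous of degree zero in the vectors representing $x$ and $y$. So for $g\in G$, the values $\Theta(gx,gy,gz)$ and $\Theta(x,y,z)$ differ by a factor of modulus one which depends only on $g$ and $z$. If any one of the three variables is fixed, the resulting matrix has norm $p^{1/2}$: after moving the fixed variable to $\infty$, it becomes convolution with $\chi$ or $\bar\chi$ on $\F_p$, up to sign.

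Define an operator on functions on $\PP\times\PP$ by
$$
\mathcal R\varphi(z,z')=\sum_{x,x',y\in\PP}\Theta(x,y,z)\overline{\Theta(x',y,z')}\,\varphi(x,x').
$$
Then $\mathcal R^*\mathcal R$ commutes with the action of $G$ on $\PP\times\PP$. Let $\mathcal R_0$ be the part of $\mathcal R$ in which all five variables lie in $\F_p$. We claim that
\begin{equation}\label{RR0}
\|\mathcal R-\mathcal R_0\|\ll p^{3/2}.
\end{equation}
The difference is a sum of five pieces, in each of which one variable equals $\infty$. The piece with $y=\infty$ is a tensor product of two matrices of norm at most $p^{1/2}$. For the piece with $x'=\infty$ we use
$$
\sum_{z,z'}\Big|\sum_y\overline{\Theta(\infty,y,z')}\sum_x\Theta(x,y,z)\varphi(x,\infty)\Big|^2\le p\sum_{y,z}\Big|\sum_x\Theta(x,y,z)\varphi(x,\infty)\Big|^2\ll p^3\|\varphi\|^2.
$$
The other three pieces, or their adjoints, have the same shape.

Let $\mathcal W$ be the space of $\varphi$ such that $\varphi(x+b,x'+b)=e_p(hb)\varphi(x,x')$ for all $b\in\F_p$. It has dimension $p+2$. The restriction of $\varphi\in\mathcal W$ to $\F_p^2$ can be written uniquely as
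$$
\varphi_\beta(x,x')=\sum_{n\bmod p}\beta(n)\,e_p\big(-nx+(n+h)x'\big),\qquad\|\varphi_\beta\|=p\|\beta\|,
$$
and we call $\beta$ the coefficient vector of $\varphi$. The substitution $z=-xw$ shows that
$$
\sum_{x,z\in\F_p}\Theta(x,0,z)e_p(mz-nx)=\chi(-1)\tau(\bar\chi)H(m,n).
$$
As $\Theta$ is invariant under translations, it follows that $\mathcal R_0\varphi_\beta=\varphi_{M_h\beta}$. By \eqref{RR0}, it is enough to show that $\mathcal R$ has norm $O(p^{3/2})$ on $\mathcal W$. By \eqref{RR0} again, a given $\varphi\in\mathcal W$ satisfies $\|\mathcal R\varphi\|\ll p^{3/2}\|\varphi\|$ provided that its coefficient vector satisfies
\begin{equation}\label{goal}
\|M_h\beta\|\ll p^{3/2}\|\beta\|.
\end{equation}

\subsection{A basis of $\mathcal W$}
Let $\phi(x)=e_p(hx)$ on $\F_p$, with $\phi(\infty)=0$. The three functions
$$
\phi(x),\qquad\phi(x'),\qquad p\,\phi(x)1_{x=x'}
$$
belong to $\mathcal W$ and to the isotypic component of the Steinberg representation. After normalization their mutual inner products are $O(p^{-1/2})$. Their coefficient vectors are $1_{n=-h}$, $1_{n=0}$ and the constant $1$.

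Next let $\mathbb T$ be either $\F_p^\times$ or the group of elements of norm one in $\F_{p^2}$, and put $s_\rho=\rho+2+\rho^{-1}$ for $\rho\in\mathbb T$. Let $\psi$ be a character of $\mathbb T$, with $\psi\ne1$ in the first case and $\psi^2\ne1$ in the second. Up to inversion of $\psi$ there are $p-1$ such pairs $(\mathbb T,\psi)$. Attached to each is a principal series or cuspidal representation of $G$. Its character $\mathrm{ch}_\psi$ is bounded by $2$ away from the identity. For $g\neq1$ with $s=(\operatorname{tr}g)^2/\det g\ne0$, the character table of $G$ gives
$$
\mathrm{ch}_\psi(g)=\pm\sum_{\rho\in\mathbb T,\ s_\rho=s}\psi(\rho),
$$
with a sign depending only on $\mathbb T$. Put $\varphi_0(x,x')=\phi(x)1_{x'=\infty}$ and
$$
\varphi^\psi(x,x')=\pm\sum_{g\in G}\mathrm{ch}_\psi(g)\,\varphi_0(g^{-1}x,g^{-1}x').
$$
These $p-1$ functions lie in $\mathcal W$. They belong to distinct isotypic components, none of which is that of the Steinberg representation. (For quadratic $\psi$ the representation is the sum of a non-trivial twist of the Steinberg representation and a character of $G$. The character contributes nothing, since $h\ne0$.)

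To find the coefficient vector of $\varphi^\psi$, let $x\ne x'$ lie in $\F_p$, and put $x_0=x'+u(x-x')$ with $u\in\F_p$. The elements of $G$ with $g\infty=x'$ and $gx_0=x$ are
$$
g(w)=x'+\frac{(x-x')(x_0-w_0)}{w-w_0},\qquad w_0=x'+u'(x-x'),\quad u'\in\F_p\setminus\{u\},
$$
and they have $s=u'^2/(u'-u)$. A given $s\ne0$ arises from $1+\leg{s(s-4u)}$ values of $u'$ if $u\neq0$, and from one value if $u=0$. Also $\phi(x_0)=e_p(-nx+(n+h)x')$ with $n=-hu$. Since $\sum_\rho\psi(\rho)=0$, the coefficient vector is $\beta_\psi+O(1)$, where
\begin{equation}\label{betapsi}
\beta_\psi(n)=\sum_{\rho\in\mathbb T}\psi(\rho)\leg{s_\rho(s_\rho+4n\bar h)}.
\end{equation}
Here the values with $x\ne x'$ determine the coefficient vector only up to an additive constant. That constant is $O(1)$, because $\varphi^\psi$ vanishes on the diagonal and $\beta_\psi$ has mean zero. Sums of the type \eqref{betapsi} were studied by Katz in \cite{Ka2}.

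The function $c(s)=\leg s\sum_{s_\rho=s}\psi(\rho)$ is supported on at most $(p+3)/2$ points, and $\|c\|^2\ge p-O(1)$. Therefore
\begin{equation}\label{lower}
\|\beta_\psi\|^2=p\|c\|^2-\Big|\sum_sc(s)\Big|^2\gg p^2.
\end{equation}
In particular $\varphi^\psi\ne0$, and our $p+2$ functions form a basis of $\mathcal W$. The operator $\mathcal R$ maps distinct isotypic components to orthogonal subspaces, so it suffices to check \eqref{goal} on this basis.

The entries of $M_h$ are $O(p)$. This settles \eqref{goal} for $1_{n=-h}$ and $1_{n=0}$. It also shows that the term $O(1)$ in the coefficient vector of $\varphi^\psi$ contributes $O(p^{5/2})$, which is acceptable by \eqref{lower}. It remains to prove
\begin{equation}\label{goal2}
\|M_h\beta\|\ll p^2\qquad\text{for }\beta=1\text{ and for }\beta=p^{-1/2}\beta_\psi.
\end{equation}

\subsection{The correlation sums}
Each $\beta$ in \eqref{goal2} is bounded. Away from $n=0,-h$ it is, up to sign, the trace function of a lisse sheaf $\mathcal B$ of rank at most $3$ and weights at most $0$. Indeed, for such $n$ the sum \eqref{betapsi} belongs to a tame rank one sheaf on a torus with three points removed. This sheaf is ramified at the two roots of $s_\rho=-4n\bar h$, so its only cohomology is $H^1_c$, of dimension $3$. At $n=0,-h$ one has $\beta_\psi(n)\ll1$.

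For $x\ne0$ we have $H(1,x)=\sum_{x_1x_2=x}\chi(1-x_1)\bar\chi(1-x_2)$. Thus $p^{-1/2}H(1,x)$ is, up to sign, the trace function of the hypergeometric sheaf $\mathcal H$ with characters $(1,1;\chi,\bar\chi)$, normalized to have weight $0$. By \cite[Theorem 8.4.2]{Ka1}, this sheaf is lisse and pure of rank two away from $0,1,\infty$, it is geometrically irreducible, and its local monodromy at $0$ is a non-trivial unipotent. Its geometric monodromy group therefore contains $SL_2$.

Fix $m\ne0,-h$. Since $H(m,n)=\chi(m)H(1,n/m)$, the function $n\mapsto p^{-1}M_h(m,n)$ is a unimodular multiple of the trace function of $\mathcal H_1\otimes\mathcal H_2^\vee$ away from $n=0,-h,m$. Here $\mathcal H_1$ and $\mathcal H_2$ are the pullbacks of $\mathcal H$ by $n/m$ and $(n+h)/(m+h)$. Inertia at $n=0$ acts by a non-trivial unipotent on $\mathcal H_1$ and trivially on $\mathcal H_2$, and at $n=-h$ the roles are reversed. Taking normal closures, we see that the geometric monodromy group of $\mathcal H_1\oplus\mathcal H_2$ contains $SL_2\times SL_2$. So $\mathcal H_1\otimes\mathcal H_2^\vee$ is geometrically irreducible of rank $4$.

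As $\mathcal B$ has smaller rank, $H^2_c$ of $\mathcal H_1\otimes\mathcal H_2^\vee\otimes\mathcal B$ vanishes. The dimension of $H^1_c$ is bounded absolutely, since the sheaf is built from Kummer sheaves by a bounded number of the standard operations \cite[Theorem 6.8]{SFFK}. Deligne's theorem \cite{De} now gives $(M_h\beta)(m)\ll p^{3/2}$. For $m=0,-h$ the trivial bound $O(p^2)$ is enough. This proves \eqref{goal2}, and with it Proposition~\ref{prop:prime}. \qed

\section{An operator norm modulo a prime power}\label{sect:power}

Let $r\ge2$, $0\le j\le r-2$ and $h\in\Z_p$. For $m,n_1\in\Z_p$ put $n=p^{2j}n_1$ and $t=m-n$. When $p\nmid t$, consider the pairs $w=p^jw_1$, $w'=p^jw_1'$, with $w_1$ and $w_1'$ units, such that
\begin{equation}\label{surface}
tw^2=-n,\qquad tw'^2=-(n+h).
\end{equation}
Define
$$
\Phi^\pm(m,n_1)=\sum_{w,w'}\leg{w_1w_1'}^{r-j}\chi(1-w)^2\,\bar\chi(1-w')^2,
$$
where $\Phi^+$ is the sum over pairs with $w_1\equiv w_1'\pmod p$, and $\Phi^-$ is the sum over the other pairs. Set $\Phi^\pm=0$ if $p\mid t$.

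\begin{proposition}\label{prop:power}
\textup{(i)} Suppose that $\ord h>2j$, and let $\lambda=r+j-\ord h$. If $\lambda\le0$, then $\Phi^+$ has period $p$ in both variables. If $\lambda\ge1$, then it has period $p^\lambda$, and as a $p^\lambda\times p^\lambda$ matrix it has norm $O(p^{\lambda/2})$.

\textup{(ii)} If $j=0$, then $\Phi^-$ has period $q$, and as a $q\times q$ matrix it has norm $O(q^{1/2})$.
\end{proposition}

\begin{proof}
Only pairs with $1-w$ and $1-w'$ units contribute. Let $\sigma=\ord(w-w')$. In case (i) the identity
\begin{equation}\label{diff}
w-w'=\frac{h}{p^j\,t\,(w_1+w_1')}
\end{equation}
gives $\sigma=\ord h-j$. In case (ii) $\sigma=0$, and we put $\lambda=r$. Thus $\lambda=r-\sigma$ in both cases. If $\lambda\le0$, every term of $\Phi^+$ equals $1$, and the number of terms depends only on $m$ and $n_1$ modulo $p$. Assume from now on that $\lambda\ge1$.

Call the terms with $m,n_1,w_1,w_1'$ in given classes modulo $p$ a \emph{block}. On a block, $w_1$, $w_1'$ and $p^{-\sigma}(w-w')$ are units, given by power series with coefficients in $\Z_p$ in the increments of $m$ and $n_1$. The summand is a constant of modulus one times $e_{p^\lambda}(\phi)$, where
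$$
\phi=2\kappa p^{-\sigma}\log\frac{1-w}{1-w'}+\text{constant}.
$$
From \eqref{surface} we get $\partial_mw=-w/(2t)$ and $\partial_nw=(w^2-1)/(2tw)$, and likewise for $w'$. Hence
\begin{equation}\label{derivs}
\partial_m\phi=\frac{\kappa\,p^{-\sigma}(w-w')}{t(1-w)(1-w')},\qquad
\partial_{n_1}\phi=-\frac{\kappa\,p^{-\sigma}(w-w')}{t\,w_1w_1'},\qquad
\partial_m\partial_{n_1}\phi=-\frac{\partial_{n_1}\phi}{2t}.
\end{equation}
All three are units, and are power series with integral coefficients. Since $p$ is odd, an increment divisible by $p^i$, $i\ge1$, in either variable changes $\phi$ by its linear term modulo $p^{2i}$. This gives the periodicity.

Suppose first that $\lambda\ge2$, and consider one block. Two of its rows $m,m'$ with $i=\ord(m-m')\le\lambda-2$ are orthogonal. Indeed, as the mixed derivative is a unit, adding $p^{\lambda-i-1}$ to $n_1$ multiplies their inner product by a non-trivial $p$-th root of unity. So each row is orthogonal to all but $p$ rows. Each row has $p^{\lambda-1}$ entries, and therefore the block has norm at most $p^{\lambda/2}$.

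The columns of the block are supported on one class of $m$ modulo $p$, and are multiplied by $e_p(\partial_m\phi)$ under $m\to m+p^{\lambda-1}$. Hence blocks with different values of $(m,\partial_m\phi)$ modulo $p$ have orthogonal column spaces. In the same way, blocks with different values of $(n_1,\partial_{n_1}\phi)$ modulo $p$ have orthogonal row spaces.

The blocks correspond to $\F_p$-points of the surface
$$
tw_1^2=-n_1,\qquad tw_1'^2=-n_1-p^{-2j}h,
$$
and $m,n_1$ are local coordinates at these points. By \eqref{diff} and \eqref{derivs}, the two first derivatives of $\phi$ reduce to rational functions of bounded degree on the surface. Because the mixed derivative does not vanish, the points with a prescribed value of $(m,\partial_m\phi)$, or of $(n_1,\partial_{n_1}\phi)$, are isolated solutions of a system of bounded degree. By B\'ezout's theorem there are $O(1)$ of them. The Cauchy--Schwarz inequality now shows that the sum of all the blocks has norm $O(p^{\lambda/2})$.

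Suppose finally that $\lambda=1$. Then we are in case (i), and by \eqref{diff} the summand is
$$
e_p\left(\frac{\kappa'}{t\,w_1(1-w)}\right),\qquad\kappa'=-\kappa hp^{-\ord h}.
$$
The row $m\equiv0$ has norm $O(p^{1/2})$. In the other rows put $x=\bar m$, $x'=\bar n_1$ and $s=\overline{mw_1}$. If $j\ge1$, then $t\equiv m$, the summand is $e_p(\kappa's)$, and $s^2=-xx'$. If $j=0$, then $t(1-w^2)=m$, the summand is $e_p(\kappa'x)e_p(\kappa's)$, and $s^2=x(x-x')$. In the second case the missing diagonal $m\equiv n$ changes the norm by at most $1$. It therefore suffices to bound the matrix
$$
E(x,x')=\sum_{s^2=x(\delta x-x')}e_p(\kappa's),\qquad x\in\F_p^\times,\ x'\in\F_p,
$$
for $\delta\in\{0,1\}$. The sum $\sum_{x'}E(x,x')e_p(\zeta x')$ vanishes for $\zeta=0$. For $\zeta\ne0$ it is a quadratic Gauss sum, equal to a constant of modulus $p^{1/2}$ times
$$
\leg{\zeta x}e_p\left(x\big(\delta\zeta+\kappa'^2\,\overline{4\zeta}\big)\right).
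$$
The map $\zeta\mapsto\delta\zeta+\kappa'^2\,\overline{4\zeta}$ is at most two-to-one, so Parseval's identity gives $\|E\|\le(2p)^{1/2}$.
\end{proof}

\section{Shifted sums with a factored shift}\label{sect:sums}

\subsection{Splitting the local factors}
Let $q=p^r$ be the exact power of $p$ in $Q$, and write $K_q$ for the corresponding factor of $K_\chi$. Let $p^\nu$ be the exact power of $p$ in $D$, and put $\mu=r-\nu$.

We say that a function $g$ on $\Z_p$ is \emph{admissible} if there are an integer $\varrho\ge\nu$ and functions $X:\Z_p^2\to\C^2$ and $Y:\Z/p^\varrho\Z\to\C^2$ with the following two properties. First, $X(m,n)$ is unchanged when $m$ and $n$ are multiplied by the same unit, and
$$
g(u)=\langle X(1+u,u),Y(u)\rangle.
$$
Second, for every $h\in p^\varrho\Z_p$, the function
$$
\Phi_h(m,n)=\langle X(m,n),X(m+h,n+h)\rangle
$$
has period $p^\mu$ in both variables, and as a $p^\mu\times p^\mu$ matrix it satisfies
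\begin{equation}\label{adm}
\|Y\|^2\,\|\Phi_h\|\ll q^{1/2}(h,q)^{1/2}.
\end{equation}
Scalar valued $X$ and $Y$ are of course allowed. The factor $Y$ is the one which the Cauchy--Schwarz inequality will remove.

\begin{proposition}\label{prop:split}
For matrices with $p\nmid t=ad-bc$, the sum $K_q\mat abcd$ is a sum of $O(r)$ expressions
$$
q^{1/2}\,\chi'(t)\,\alpha'(a,d)\,\beta'(b,c)\,g(bc/t).
$$
In each of them $\chi'$ is a character modulo $q$, $\alpha'(a,d)\ll(a,d,q)^{1/2}$, $\beta'(b,c)\ll(b,c,q)^{1/2}$, and $g$ is bounded and admissible.
\end{proposition}

\begin{proof}
If $q=27$, we split $a,b,c,d$ into classes modulo $27$ and take $g=X=Y=1$ and $\varrho=\nu$. Otherwise we use Proposition~\ref{prop:K} and \eqref{flip}, absorbing the conditions on $(a,d)$ and on $(b,c)$ into $\alpha'$ and $\beta'$.

The case $p\mid(a,d)$ matters only for $q=p$. There we let $g=Y$ be the indicator function of $p\mid1+u$, with $\varrho=1$ and $X(m,n)=1_{p^\mu\mid m}$. Then $\|Y\|^2\|\Phi_h\|\le p^{1/2}$. It remains to show that each $g_j$ is admissible, and there are four cases.

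\emph{Case 1: $2j\ge\mu$.} Take $\varrho=r+j$, $Y=g_j$ and $X(m,n)=1_{p^\mu\mid n}$. Then $\|Y\|^2\ll p^{r-j}$ and $\|\Phi_h\|=p^{\mu/2}\le p^j$. Since $q\mid h$, this gives \eqref{adm}.

\emph{Case 2: $2j<\mu$ and $r=1$.} Here $j=\nu=0$. Take $\varrho=0$, $Y=1$ and $X(m,n)=p^{-1/2}\bar\chi(m-n)H(m,n)$. Then $\Phi_h$ is $p^{-1}M_h$ with its diagonal removed. So \eqref{adm} is trivial for $p\mid h$, and follows from Proposition~\ref{prop:prime} for $p\nmid h$.

In the last two cases $2j<\mu$ and $r\ge2$. It follows that $j\le r-2$, and $g_j$ is given by \eqref{gj}.

\emph{Case 3: $\nu+j\ge1$.} Take $\varrho=\nu+3j$, so that $\varrho>2j$. Distinguish the two square roots $w$ in \eqref{gj} according to whether $w/p^j$ or $-w/p^j$ is congruent modulo $p$ to one of $1,\dots,(p-1)/2$. For $p\nmid m-n$, let the two coordinates of $X(m,n)$ be the two terms of the sum in \eqref{gj} at $u=n/(m-n)$. Let $X=0$ if the sum is empty or $p\mid m-n$. Let $Y=\bar\varepsilon_j(1,1)$ on $p^{2j}\Z_p$ and $Y=0$ elsewhere. Then $\|Y\|^2=2p^{\nu+j}$.

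For $p^\varrho\mid h$, the function $\Phi_h(m,n)$ is supported on $p^{2j}\mid n$, where it equals $\Phi^+(m,p^{-2j}n)$. In Proposition~\ref{prop:power}(i) we have $\max(\lambda,1)\le\mu-2j$, so $\Phi_h$ has period $p^\mu$. If $\lambda\ge1$, each row of $\Phi^+$ is repeated $p^{\mu-\lambda}$ times in $\Phi_h$, and each column $p^{\mu-2j-\lambda}$ times. Using the trivial bound when $\lambda\le0$, we find that in all cases
\begin{equation}\label{plus}
\|\Phi_h\|\ll p^{\mu-j-\max(\lambda,0)/2}\le p^{\mu-j}\,\frac{(h,q)^{1/2}}{q^{1/2}}.
\end{equation}
This gives \eqref{adm}.

\emph{Case 4: $\nu=j=0$.} Take $\varrho=0$, $Y=1$ and $X(m,n)=g_0(n/(m-n))$, with $X=0$ if $p\mid m-n$. Then $\Phi_h=\Phi^++\Phi^-$. The first term vanishes unless $p\mid h$, and is then bounded as in \eqref{plus}. The second is bounded by Proposition~\ref{prop:power}(ii).
\end{proof}

\subsection{The application of Cauchy--Schwarz}
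\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Put $M=UV$. Multiply together the decompositions of Proposition~\ref{prop:split}, absorb the characters of $t=\ell v$ into $\xi$ and $\eta$, and collect the terms with $ad=m$ and $bc=n$. The sum in the theorem becomes a sum of $O(Q^\epsilon)$ expressions $Q^{1/2}S$, where
$$
S=\sum_{\ell,v}\xi_\ell\eta_v\sum_{m-n=\ell v}\alpha(m)\beta(n)\,\big\langle X(m,n),Y(n\overline{\ell v})\big\rangle.
$$
Here $X$ and $Y$ are the tensor products of the local functions, and $Y$ is defined modulo $D^*=\prod p^\varrho$, a multiple of $D$. Operator norms multiply under tensor products. So for $D^*\mid h$, the matrix $\Phi_h$ formed from $X$ is defined modulo $Q/D$ and satisfies
\begin{equation}\label{admglobal}
\|Y\|^2\|\Phi_h\|\ll Q^{1/2+\epsilon}(h,Q)^{1/2}.
\end{equation}

The new sequences $\alpha(m)$ and $\beta(n)$ are supported on non-zero integers of size $O(M)$. We have $\alpha(m)\ll Q^\epsilon e^{1/2}$, where $e$ is the largest divisor of $Q$ with $e^2\mid m$, and similarly for $\beta$. Hence
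\begin{equation}\label{fourth}
\sum_m|\alpha(m)|^4+\sum_n|\beta(n)|^4\ll Q^\epsilon M.
\end{equation}

For $v\in\Z$ and $u$ modulo $D^*$ put
$$
Z(v,u)=\sum_\ell\xi_\ell\sum_{\substack{m-n=\ell v\\ n\equiv\ell u\ (D^*)}}\alpha(m)\beta(n)X(m,n).
$$
Then $S=\sum_v\eta_v\sum_u\langle Z(v,u),Y(u\bar v)\rangle$, and therefore
\begin{equation}\label{CS}
|S|^2\ll V\|Y\|^2\sum_{v\in\Z}\ \sum_{u\bmod D^*}\|Z(v,u)\|^2.
\end{equation}
Open the square, with variables $\ell,m,n$ and $\ell',m',n'$. The two triples have the same $v$ and $u$ exactly when $m\equiv n\pmod\ell$ and
$$
\ell m'-\ell'm=\ell n'-\ell'n=h,\qquad D^*\mid h.
$$
In that case $X(m',n')=X(m+h/\ell',n+h/\ell')$, where $\ell'$ is inverted in $\Z_p$ for each $p\mid Q$. The double sum in \eqref{CS} is thus
\begin{equation}\label{opened}
\sum_{\ell,\ell'}\xi_\ell\bar\xi_{\ell'}\sum_{D^*\mid h}\ \sum_{m\equiv n\ (\ell)}\alpha_{\ell,\ell',h}(m)\,\beta_{\ell,\ell',h}(n)\,\Phi_{h/\ell'}(m,n).
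\end{equation}
Here $\alpha_{\ell,\ell',h}(m)=\alpha(m)\,\overline{\alpha((\ell'm+h)/\ell)}$, interpreted as zero if the argument is not an integer, and $\beta_{\ell,\ell',h}$ is defined in the same way. Only $h\ll UM$ occur.

In a fixed class modulo $\ell$, the variables $m$ and $n$ run over $O(V)$ consecutive terms of a progression whose difference is prime to $Q$. They meet each class modulo $Q/D$ at most $O(1+VD/Q)$ times. Summing over the classes modulo $\ell$ by Cauchy--Schwarz, we see that the innermost sum in \eqref{opened} is
$$
\ll\left(1+\frac{VD}Q\right)\|\Phi_{h/\ell'}\|\left(\|\alpha_{\ell,\ell',h}\|^2+\|\beta_{\ell,\ell',h}\|^2\right).
$$
Now use $2|\alpha(m)\alpha(m')|^2\le|\alpha(m)|^4+|\alpha(m')|^4$ and symmetry. Given $m$, $\ell'$ and $h$, the non-zero product $\ell m'$ is determined, which leaves $O(Q^\epsilon)$ choices for $\ell$ and $m'$. By \eqref{fourth},
$$
\sum_{\ell,\ell'}\sum_{D\mid h}(h,Q)^{1/2}\|\alpha_{\ell,\ell',h}\|^2\ll Q^\epsilon MU\sum_{\substack{h\ll UM\\D\mid h}}(h,Q)^{1/2}\ll Q^\epsilon MU\left(Q^{1/2}+\frac{UM}{D^{1/2}}\right).
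$$
The same bound holds with $\beta$ in place of $\alpha$. Inserting these estimates and \eqref{admglobal} into \eqref{CS}, we obtain
$$
|S|^2\ll Q^{1+\epsilon}M^2\left(1+\frac{VD}Q\right)\left(1+\frac{UM}{(QD)^{1/2}}\right),
$$
and the theorem follows.
\end{proof}

\section{Application to the central value}\label{sect:sub}

We first insert Theorem~\ref{thm:sum} into the formula of Proposition~\ref{prop:kernel}.

\begin{proposition}\label{prop:amp}
Let $U,V,\xi,\eta$ be as in Theorem~\ref{thm:sum}, with $\xi$ and $\eta$ supported on integers prime to $N_0Q$. Then for $N_0^{-1/2}\le y\le Q^{1/2}$,
$$
\sum_{\ell,v}\xi_\ell\eta_v\langle T_{\ell v}\Psi_y,\Psi_y\rangle\ll Q^{1+\epsilon}(UV)^{1/2}\Delta(U,V).
$$
\end{proposition}

\begin{proof}
Put $M=UV\le Q$, so that $M\le t=\ell v\le16M$. In \eqref{geom} we have
\begin{equation}\label{box}
a,\ b/y,\ cy,\ d\ \ll M^{1/2}.
\end{equation}
In particular $a,d\ll Q^{1/2}$ and $b,c\ll Q$.

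We begin with the terms in which $abcd=0$. If $c=0$, then $ad=t$, and by primitivity the local factor of $K_\chi$ has modulus $|q\,1_{q\mid b}-(q/p)1_{q\mid pb}|$. So $|K_\chi|\le(b,Q)$. By \eqref{flip}, $|K_\chi|\le(c,Q)$ if $b=0$. If $ad=0$, then $bc=-t$, and Proposition~\ref{prop:split} gives $K_\chi\ll Q^{1/2+\epsilon}(a,d,Q)^{1/2}$. For each $t$ these terms contribute $O(t^{-1/2}Q^{1+\epsilon})$ to \eqref{geom}, and their total is $O(Q^{1+\epsilon}M^{1/2})$.

For the other terms, choose a fixed smooth, compactly supported function $W_1$ on the space of real $2\times2$ matrices, such that $W_1(g)=(\det g)^{-1/2}W((\det g)^{-1/2}g)$ when $1\le\det g\le16$. Then
$$
t^{-1/2}W\left(t^{-1/2}\mat a{b/y}{cy}d\right)=M^{-1/2}W_1\left(M^{-1/2}\mat a{b/y}{cy}d\right).
$$
Keep the restrictions \eqref{box} and apply Fourier inversion to $W_1$. This separates $(a,d)$ from $(b,c)$ at the cost of a bounded factor. Since $ad\ll M$ and $bc\ll M$, Theorem~\ref{thm:sum} applies.
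\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
We may assume that $Q$ is large. We may also assume that $D\le Q^{1/2}$, since for larger $D$ the bound \eqref{main} follows from the one for $Q/D$. Put
$$
(U_0,V_0)=\begin{cases}\big(1,\ (QD)^{1/2}\big)&\text{if }D\le Q^{1/3},\\[2pt]
\big(D^{3/4}Q^{-1/4},\ Q/D\big)&\text{if }Q^{1/3}<D\le Q^{1/2},\end{cases}
$$
and let $U=Q^\epsilon U_0$ and $V=4Q^\epsilon V_0$. In both cases
$$
1\le U_0\le V_0\le Q/D,\qquad U_0^2V_0=(QD)^{1/2},\qquad U_0V_0\le Q^{2/3}.
$$
Thus $UV\le Q$ and $\Delta(U,V)\ll Q^{O(\epsilon)}$.

For $x\in\{U,V\}$ define
$$
\mathcal A_x=\sum_\ell\overline{A(\ell)}\,T_\ell,\qquad\Lambda_x=\sum_\ell|A(\ell)|^2,
$$
where $\ell$ runs over the primes in $(x^{1/2},2x^{1/2}]$ which do not divide $N_0Q$. The two sets of primes are disjoint. We have $|A(\ell)|\le2$, and the prime number theorem for the Rankin--Selberg convolution of $f$ with $\bar f$ gives $\Lambda_x\asymp x^{1/2}/\log x$.

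Let $\mathcal A=\mathcal A_U\mathcal A_V$. Then $\Lambda_U\Lambda_VI(y)=\langle F_Q,\mathcal A^*\Psi_y\rangle$, and so by \eqref{Fnorm},
\begin{equation}\label{amplified}
\Lambda_U^2\Lambda_V^2\,|I(y)|^2\ll Q^{1+\epsilon}\langle\mathcal A\mathcal A^*\Psi_y,\Psi_y\rangle.
\end{equation}
By \eqref{hecke},
$$
\mathcal A_x\mathcal A_x^*=\Lambda_xT_1+\sum_{\ell_1,\ell_2}\overline{A(\ell_1)}A(\ell_2)\bar\chi_1(\ell_2)\,T_{\ell_1\ell_2}.
$$
The inner product in \eqref{amplified} therefore splits into four sums of the kind treated in Proposition~\ref{prop:amp}. They have parameters $U'\in\{1,U\}$ and $V'\in\{1,V\}$, and carry a factor $O((UV/U'V')^{1/2})$. As $\Delta$ is increasing in both variables, each contributes $O(Q^{1+\epsilon}(UV)^{1/2})$. It follows that
$$
I(y)\ll Q^{1+\epsilon}(U_0V_0)^{-1/4}\qquad\text{for }N_0^{-1/2}\le y\le Q^{1/2}.
$$
Proposition~\ref{prop:LtoI} now gives $L(\thf,f,\chi)\ll Q^{1/2+\epsilon}(U_0V_0)^{-1/4}$. This is $Q^{3/8+\epsilon}D^{-1/8}$ in the first case and $Q^{5/16+\epsilon}D^{1/16}$ in the second, which proves \eqref{main}.

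To deduce \eqref{main2}, take $D=Q/P$ if $P\ge Q^{1/2}$. If $P<Q^{1/2}$, then $Q$ has a divisor $D$ in $[Q^{1/4},Q^{1/2}]$. Indeed, one may take $D=P$ if $P\ge Q^{1/4}$, and otherwise multiply prime factors of $Q$ together until the product first reaches $Q^{1/4}$. For such a divisor both terms of \eqref{main} are $O(Q^{11/32+\epsilon})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. (2) \textbf{172} (2010), 1679--1718.

\bibitem{BH} V. Blomer and G. Harcos, \emph{Hybrid bounds for twisted $L$-functions}, J. Reine Angew. Math. \textbf{621} (2008), 53--79; Addendum, ibid. \textbf{694} (2014), 241--244.

\bibitem{BM1} V. Blomer and D. Mili\'cevi\'c, \emph{$p$-adic analytic twists and strong subconvexity}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{48} (2015), 561--605.

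\bibitem{BM2} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015), 453--516.

\bibitem{Bu} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London Math. Soc. (3) \textbf{13} (1963), 524--536.

\bibitem{By} V. A. Bykovskii, \emph{A trace formula for the scalar product of Hecke series and its applications}, Zap. Nauchn. Sem. POMI \textbf{226} (1996), 14--36.

\bibitem{CI} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. (2) \textbf{151} (2000), 1175--1216.

\bibitem{De} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{52} (1980), 137--252.

\bibitem{DFI} W. Duke, J. Friedlander, and H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. \textbf{112} (1993), 1--8.

\bibitem{FKM} \'E. Fouvry, E. Kowalski, and Ph. Michel, \emph{Algebraic twists of modular forms and Hecke orbits}, Geom. Funct. Anal. \textbf{25} (2015), 580--657.

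\bibitem{HC} Harish-Chandra, \emph{Discrete series for semisimple Lie groups. II}, Acta Math. \textbf{116} (1966), 1--111.

\bibitem{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

\bibitem{HH} J. Hoffstein and T. A. Hulse, \emph{Multiple Dirichlet series and shifted convolutions}, with an appendix by A. Reznikov, J. Number Theory \textbf{161} (2016), 457--533.

\bibitem{Ho} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973), 1--11.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ., vol. 53, 2004.

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. (2) \textbf{141} (1995), 301--320.

\bibitem{Ka1} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud., vol. 124, Princeton Univ. Press, 1990.

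\bibitem{Ka2} N. M. Katz, \emph{Estimates for Soto-Andrade sums}, J. Reine Angew. Math. \textbf{438} (1993), 143--161.

\bibitem{MS} R. Munshi and S. K. Singh, \emph{Weyl bound for $p$-power twist of $GL(2)$ $L$-functions}, Algebra Number Theory \textbf{13} (2019), 1395--1413.

\bibitem{PY1} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet $L$-functions of cube-free conductor}, Ann. of Math. (2) \textbf{192} (2020), 437--486.

\bibitem{PY2} I. Petrow and M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions along a coset and the Weyl bound}, Duke Math. J. \textbf{172} (2023), 1879--1960.

\bibitem{SFFK} W. Sawin, A. Forey, J. Fres\'an, and E. Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. \textbf{36} (2023), 653--726.

\end{thebibliography}

\end{document}
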